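# Generic Complements of Hypersurfaces of Total Degree at Least $2n+1$

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Some tools. 3. Vector fields on the universal complement. 4. Lines with two points of high contact. 5. Subvarieties of generic complements. 6. Entire curves and integral points. 7. Families of polynomial curves. 8. A second main theorem.

## 1. Introduction

The complement of a general hypersurface of large degree in $\mathbb P^n$ is expected to be hyperbolic in three senses. It should contain no entire curve, all its subvarieties should be of log general type, and it should have finitely many integral points. Lines show that the degree has to be at least $2n+1$ [Za].

Fix $n\ge2$ and positive integers $d_1,\dots,d_k$ with sum $d\ge 2n+1$. Let $V_j$ be the space of forms of degree $d_j$ in $n+1$ variables, let $V=\bigoplus V_j$, and let $N=\dim V$. For $P\in V$ put $D_P=\{P_1\cdots P_k=0\}$. The *strata* of $P$ are the sets
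$$U_I(P)=\{x\in\mathbb P^n: P_j(x)=0\iff j\in I\},\qquad I\subset\{1,\dots,k\}.$$
Following Kobayashi and Zaidenberg, Dethloff, Schumacher and Wong [DSW] stated:

**Conjecture 1.1.** *For $P$ outside a proper algebraic subset of $V$, the complement $\mathbb P^n\setminus D_P$ is complete hyperbolic and hyperbolically embedded.*

They proved it for three conics. Guo, Hou and Xie [GHX1] have now settled the whole case $n=2$.

In higher dimension, entire curves in generic complements are algebraically degenerate if $k\ge n+1$ [NWY]. For $k=1$, hyperbolicity is known for almost every $P$, and for $n\ge9\cdot10^{13}$ the exceptional set has Hausdorff codimension $2(d-2n)$; see [GHX3] and the introduction of [GHX2]. An extension to several components is indicated in [GHX3]. That method gives neither an algebraic exceptional set nor a second main theorem, and [GHX2] lists the latter as open for $n\ge3$, $d=2n+1$. On the algebraic side, Pacienza and Rousseau [PR] showed that the subvarieties of a *very* general complement are of log general type.

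We prove two theorems, valid for all $n$ and all tuples of degrees. The first gives the algebraic and arithmetic forms of the conjecture on a Zariski open set.

**Theorem 1.2.** *There is an algebraic subset $\Sigma\subset V$ of codimension $d-2n$ such that for $P\notin\Sigma$:*

*(a) Every subvariety of positive dimension of every stratum is of log general type.*

*(b) Every nonconstant entire curve in a stratum lifts to a Zariski dense entire curve in a projective manifold of general type, of dimension between $3$ and $n$.*

*(c) If $P$ is defined over a number field $K$, then for every finite set of places $S$, every set of $S$-integral points of $\mathbb P^n\setminus D_P$ is finite.*

*No algebraic subset of larger codimension has property (a).*

Call $f=[f_0:\dots:f_n]:\mathbb C\to\mathbb P^n$ *differentially algebraic* if each quotient $f_a/f_b$, $f_b\not\equiv0$, satisfies an algebraic differential equation. This class contains the curves given by exponential polynomials, elliptic functions, meromorphic solutions of linear equations with rational coefficients, and meromorphic Painlevé transcendents. No bound on the order or degree of the equations is imposed.

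**Theorem 1.3.** *Let $c$ be an integer with $0\le c<d-2n$. There is a set $E_c\subset V$ of Hausdorff dimension $2(N-c-1)$ with the following property. If $P\notin E_c$, every transcendental differentially algebraic curve $f$ not contained in $D_P$ satisfies*
$$(d-2n-c)\,T(f,r)\le N_f(D_P,r)+o(T(f,r))\tag{1}$$
*outside a set of $r$ of finite measure. No set of smaller dimension has this property. The tuples in $E_c$ with real coefficients form a set of dimension at most $N-c-1$.*

These results fall short of Conjecture 1.1 for $n\ge3$. We do not exclude entire curves which are not differentially algebraic and whose Zariski closure has dimension at least three. By (b), the conjecture, including its Zariski openness, would follow from the Green–Griffiths conjecture for projective manifolds (Corollary 6.1).

Theorem 1.2 depends on three deep results from very recent preprints, quoted in section 2. Its other ingredients are the vector fields of Clemens, Ein and Voisin [Vo], [PR], a Kummer cover, and the device of Caporaso, Harris and Mazur [CHM] of applying Lang's conjecture to the total space of a family. In dimension two, the passage from very general to general was made by other means in [XZ] and [GHX1].

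Theorem 1.3 does not use those three results. From [GHX3] we take the idea of approximating discs by polynomial curves and differentiating these with respect to the equation, over a thin neighbourhood of the exceptional set. In that paper, the number of free coefficients makes the derivatives exponentially large. We observe that a differentially algebraic curve has approximants which depend rationally on boundedly many parameters. A Sard argument in the manner of Yomdin then loses arbitrarily little, and a single Jacobian, as in [CG], gives the sharp constant.

Sections 2 and 3 contain preliminaries, and section 4 contains the examples showing sharpness. Theorem 1.2 is proved in sections 5 and 6, and Theorem 1.3 in sections 7 and 8.

## 2. Some tools

**a) Varieties of general type.** The first statement is the geometric Lang conjecture, which we use in the form recorded in [SF, Theorem 3.4]. The second is the Bombieri–Lang conjecture, whose proof is announced in [OA]. The third is contained in [GHX1, Theorem 1.1].

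**Theorem 2.1.** *A complex projective manifold of general type has a nonempty Zariski open subset such that every irreducible closed subvariety meeting it is of general type.*

**Theorem 2.2.** *The rational points of a variety of general type and positive dimension over a number field are not Zariski dense.*

**Theorem 2.3.** *A smooth projective surface of general type contains no Zariski dense entire curve.*

We also use Kollár's theorem [Ko]: a fibre space whose base and general fibre are of general type is of general type.

**b) Value distribution.** Let $G$ be a reduced representation of $f$. We use
$$T(f,r)=\int_0^{2\pi}\log\|G(re^{i\theta})\|\frac{d\theta}{2\pi}-\log\|G(0)\|,$$
$$m(f,r)=\sum_j\int_0^{2\pi}\log\frac{\|G\|^{d_j}}{|P_j(G)|}(re^{i\theta})\frac{d\theta}{2\pi}.$$
The integrands in $m$ are bounded below. The First Main Theorem reads $m(f,r)+N_f(D_P,r)=d\,T(f,r)+O(1)$.

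We call $r$ *regular* if $T(f,r+1/T(f,r))\le2T(f,r)$. By Borel's lemma the other radii have finite measure. If $f$ is transcendental, then $\log r=o(T(f,r))$.

For a function $w$ on the unit circle and a positive integer $L$ put
$$M(w)=\int_0^{2\pi}\log|w(e^{i\theta})|\frac{d\theta}{2\pi},\qquad M_L(w)=\max_{|\omega|=1}\frac1L\sum_{\zeta^L=\omega}\log|w(\zeta)|.$$
For a vector valued $w$, we read $|w|$ as its norm.

**Lemma 2.4.** *If $w\ne0$ is a scalar or vector polynomial of degree at most $L$, then $M(w)\le M_L(w)\le M(w)+\log2$. In the scalar case the mean of $\log^+|w'/w|$ on the unit circle is $O(\log(L+1))$.*

*Proof.* By the Fejér–Riesz theorem we may assume that $w$ is scalar. Averaging over $\omega$ gives the first inequality. The second follows from
$$\prod_{\zeta^L=\omega}|\zeta-a|=|\omega-a^L|\le2\max(1,|a|)^L,$$
applied to each root $a$ of $w$. Finally $|w'/w|^{1/2}\le\sum_a|\zeta-a|^{-1/2}$ has mean $O(L)$, and the logarithm is concave. ∎

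**c) Semialgebraic sets.** Consider semialgebraic sets in a bounded number of real variables. We say that such a set has *complexity $\Lambda^{O(1)}$* if it is described by $\Lambda^{O(1)}$ polynomials of degree $\Lambda^{O(1)}$, with arbitrary real coefficients. The complexity of a map is that of its graph.

Cylindrical decomposition [BPR] gives the following facts. Complexity $\Lambda^{O(1)}$ is preserved by a bounded number of Boolean operations and projections. A surjection of this complexity has a section of this complexity, and the section is $C^1$ outside a set of smaller dimension. A function of one variable of this complexity is continuous and monotone on each of $\Lambda^{O(1)}$ intervals and points which partition its domain.

Apply the last fact on lines parallel to the axes. For a function $\psi$ of complexity $\Lambda^{O(1)}$ on an open subset $B$ of a fixed cube, we get
$$\int_B\|\nabla\psi\|\le\Lambda^{O(1)}\sup_B|\psi|.\tag{2}$$

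## 3. Vector fields on the universal complement

Let $\mathcal X=\mathbb P^n\times V$ and $\mathcal D_j=\{P_j(x)=0\}$. We write $H$ for the hyperplane class and for all its pullbacks. In an affine chart of $\mathbb P^n$, the functions $P_j(x)$ are part of a coordinate system on $\mathcal X$. So $\mathcal D=\sum\mathcal D_j$ has simple normal crossings.

Let $\mathcal X_I=\bigcap_{i\in I}\mathcal D_i$, let $\mathcal D^I$ be the restriction of $\sum_{j\notin I}\mathcal D_j$ to $\mathcal X_I$, and let $\mathcal U_I=\mathcal X_I\setminus\mathcal D^I$. Adjunction gives
$$K_{\mathcal X_I}+\mathcal D^I=(d-n-1)H.\tag{3}$$

A tangent vector to $\mathbb C^{n+1}\times V$ at $(x,P)$ is a pair $v=(A,Q)$. The derivative of $P_j(x)$ along $v$ is
$$\lambda_j(v)=Q_j(x)+dP_j(x)A.$$
Write $X_0,\dots,X_n$ for the variables of the forms and $e_0,\dots,e_n$ for the standard basis. Consider the fields
$$(x_ae_b,\,-X_a\partial_bP),\qquad(0,P_j),\qquad\big(0,(x_aX_b-x_bX_a)R\big).\tag{4}$$
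In the last two only the component in $V_j$ is nonzero, and $R$ is a monomial of degree $d_j-1$.

**Lemma 3.1.** *The fields (4) span the tangent space at every point where all $P_j(x)\ne0$. The bundle $T_{\mathcal X_I}(-\log\mathcal D^I)\otimes H$ is globally generated.*

*Proof.* The fields of the first and third kind annihilate all the functions $P_j(x)$. The field $(0,P_j)$ multiplies $P_j(x)$ by one and annihilates the others.

For $x\ne0$, the fields of the first kind project onto $\mathbb C^{n+1}$. Those of the third kind span the tuples of forms vanishing at $x$. Those of the second kind give the $k$ remaining logarithmic directions. This proves the first claim.

The first two kinds descend to sections of $T_{\mathcal X}(-\log\mathcal D)$, and the third kind to sections of its twist by $H$. Hence this twist is globally generated. Its restriction to $\mathcal X_I$ surjects onto $T_{\mathcal X_I}(-\log\mathcal D^I)\otimes H$. ∎

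At a point where all $P_j(x)\ne0$, we define the norm
$$|v|=\frac{\|A\|}{\|x\|}+\|Q\|+\sum_j\left|\frac{\lambda_j(v)}{P_j(x)}\right|.$$

**Lemma 3.2.** *There is a constant $C$, depending only on $n$ and the degrees, such that any $N+n+1$ tangent vectors at such a point satisfy*
$$|\det(v_1,\dots,v_{N+n+1})|\le C\,\|x\|^{n+1-d}\prod_j|P_j(x)|\prod_i|v_i|.$$

*Proof.* Use the following linear coordinates on the tangent space: the entries of $A/\|x\|$, orthonormal coordinates of the projection of each $Q_j$ to the forms vanishing at $x$, and the numbers $\lambda_j(v)/P_j(x)$. All are bounded by $|v|$.

Evaluation at $x$ has norm comparable to $\|x\|^{d_j}$ on $V_j$. The change of coordinates is triangular, so its determinant is comparable to $\|x\|^{d-n-1}/\prod|P_j(x)|$ in modulus. Now apply Hadamard's inequality. ∎

**Proposition 3.3.** *Let $\mathcal Y\subset\mathcal U_I$ be closed and irreducible. Suppose that it dominates a subvariety $B\subset V$ of codimension less than $d-2n$, with relative dimension $m\ge1$. For general $P\in B$, let $Y$ be a component of the fibre.*

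*Then the closure of $Y$ has a resolution $\hat Y$ on which the reduced preimage $\Delta$ of $\mathcal D^I$ has simple normal crossings and $K_{\hat Y}+\Delta-mH$ is effective.*

*Proof.* Let $c=\operatorname{codim}B$. Take a log resolution $(\hat{\mathcal Y},\Delta)$ of the closure of $\mathcal Y$ in $\mathcal X_I$. The differential maps $T_{\hat{\mathcal Y}}(-\log\Delta)$ to the pullback of $T_{\mathcal X_I}(-\log\mathcal D^I)$. It is generically injective, of corank $\rho=n-|I|+c-m$.

By Lemma 3.1, there are $\rho$ global sections of the twist by $H$ which complete its image to a basis at a general point. By (3), the resulting determinant is a nonzero section of
$$K_{\hat{\mathcal Y}}+\Delta-(d-n-1-\rho)H.$$
Here $d-n-1-\rho=(d-2n-1-c)+|I|+m\ge m$. Restrict the section to the components of a general fibre, using generic smoothness. ∎

## 4. Lines with two points of high contact

**Proposition 4.1.** *Let $2n<e\le d$. There is a constructible subset of $V$ of dimension $N+2n-e$ with the following property. For each of its members $P$, some line not contained in $D_P$ has total intersection multiplicity at least $e$ with $D_P$ at two of its points.*

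*Proof.* Choose $a_j,b_j\ge0$ with
$$a_j+b_j\le d_j,\qquad\sum a_j\ge n,\qquad\sum b_j\ge n,\qquad\sum(a_j+b_j)=e.$$
Consider the triples $(p,q,P)$, $p\ne q$, for which each $P_j$ vanishes on the line $\overline{pq}$ to order at least $a_j$ at $p$ and at least $b_j$ at $q$. They form a vector bundle over the pairs $(p,q)$, of total dimension $N+2n-e$. It suffices to find a point at which its projection to $V$ is an immersion.

Take $p=e_0$, $q=e_1$, and restrictions of the $P_j$ to the line with exactly the prescribed orders. Move $p$ by $\sum_{i\ge1}\alpha_ie_i$ and $q$ by $\beta_1e_0+\sum_{i\ge2}\beta_ie_i$, keeping $P$ fixed. To first order, the conditions at $p$ read
$$\alpha_1R_1+\sum_{i=2}^n(\alpha_i+\beta_is)R_i=0\quad\text{in }A=\bigoplus_j\mathbb C[s]/(s^{a_j}),\tag{5}$$
where $R_i=(\partial_iP_j(e_0+se_1))_j$. The vector $R_1$ is nonzero and involves only the top powers $s^{a_j-1}$.

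At $q$ we get a similar equation, with vectors $R_i'$ and with $\alpha,\beta$ interchanged. Since $a_j+b_j\le d_j$, the vectors $R_i,R_i'$ for $i\ge2$ can all be prescribed freely.

For $\mu\ne0$, consider the automorphism of $A$ given by $s^l\mapsto\mu^{l-a_j+1}s^l$ on the $j$-th summand. It fixes $R_1$ and turns the factor $s$ in (5) into $\mu s$. The same can be done at $q$. So it suffices to treat the equations modified in this way.

Choose $R_1,\dots,R_n$ independent, and likewise $R_1',\dots,R_n'$. For $\mu=0$ the equations force $\alpha=\beta=0$. Hence they also do so for small $\mu\ne0$. ∎

## 5. Subvarieties of generic complements

We first define a finite étale Galois cover $\tilde{\mathcal U}_I\to\mathcal U_I$. If $I=\{1,\dots,k\}$, it is the identity. Otherwise let $j_0$ be the least index outside $I$. A point of the cover is then a tuple $(x,(y_j),P)$, with $x\in\mathbb C^{n+1}$ and $y_j\in\mathbb C^*$, such that
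$$P_i(x)=0\ \ (i\in I),\qquad P_{j_0}(x)=1,\qquad P_j(x)=y_j^{d+1}\ \ (j\notin I,\ j\ne j_0).$$

**Definition 5.1.** Let $Y\subset U_I(P)$ be closed, irreducible and of positive dimension. A curve $Y$ is *good* if its normalization is a hyperbolic Riemann surface. If $\dim Y\ge2$, then $Y$ is *good* if the components of its preimage in $\tilde{\mathcal U}_I$ are birational to projective manifolds of general type. Otherwise $Y$ is *bad*.

A good subvariety is of log general type, since finite étale covers preserve the logarithmic Kodaira dimension.

If $Y$ is bad, no component of its preimage is of general type. In dimension at least two this holds because the cover is Galois. For curves it holds because finite étale covers of nonhyperbolic curves have genus at most one.

**Lemma 5.2.** *The varieties $Y$ of Proposition 3.3 are good.*

*Proof.* If $m=1$, then $\deg(K_{\hat Y}+\Delta)>0$, which is the claim. If $m\ge2$ and $I=\{1,\dots,k\}$, then $\Delta=0$ and $K_{\hat Y}$ is big.

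In the remaining case, let $Y'$ be a smooth projective model of a component of the preimage. Choose it to map to $\hat Y$, with the reduced preimage $\Delta'$ of $\Delta$ having simple normal crossings. Logarithmic forms pull back, so $K_{Y'}+\Delta'-mH$ is effective.

The $x_a$ and $y_j$ are rational functions on $Y'$. Put $E=-\min_a\operatorname{div}(x_a)$, omitting any $x_a$ which vanish identically. This is an integral divisor of class $H$. The pullbacks $D_j'$ of the hypersurfaces $\{P_j=0\}$, $j\notin I$, are
$$D'_{j_0}=d_{j_0}E,\qquad D_j'=(d+1)\operatorname{div}(y_j)+d_jE\quad(j\ne j_0).$$
Thus $E$ is effective, and a component of $D_j'$ outside $E$ has multiplicity at least $d+1$. Therefore
$$\Delta'\le E+\frac1{d+1}\sum_{j\notin I}D_j'.$$
It follows that $K_{Y'}-\big(m-1-\frac d{d+1}\big)H$ is $\mathbb Q$-effective. The coefficient is positive and $H$ is big on $Y'$. So $K_{Y'}$ is big. ∎

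**Theorem 5.3.** *Let $\Sigma$ be the Zariski closure of the set of $P$ for which some stratum contains a bad subvariety. Then $\Sigma$ has codimension $d-2n$.*

*Proof.* Proposition 4.1 with $e=d$ gives a set of codimension $d-2n$ over which the complement contains a line minus at most two points. So $\operatorname{codim}\Sigma\le d-2n$.

For the converse, fix $I$. Take the Zariski closure in $\mathcal U_I$ of the union of all $Z\times\{P\}$ with $Z\subset U_I(P)$ bad, and let $\mathcal Y$ be one of its components. Each $Z\times\{P\}$ is irreducible, so it lies in some component. Hence those contained in $\mathcal Y$ have dense union in $\mathcal Y$. In particular, $\mathcal Y$ has relative dimension $m\ge1$ over the closure $B$ of its image in $V$.

Suppose that $\operatorname{codim}B<d-2n$. By Lemma 5.2, the components of a general fibre of $\mathcal Y$ are good. If $m=1$, a general fibre therefore contains no bad subvariety, which contradicts density.

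Let $m\ge2$, and let $\tilde{\mathcal Y}$ be the preimage of $\mathcal Y$ in $\tilde{\mathcal U}_I$. Choose a dominant, generically finite map $B'\to B$, with $B'$ of general type, over which the components of the generic fibre of $\tilde{\mathcal Y}$ are geometrically irreducible. This is possible because every variety has a generically finite cover of general type. Let $W$ be a component of $\tilde{\mathcal Y}\times_BB'$ which dominates $\mathcal Y$. By Kollár's theorem, $W$ is of general type.

Apply Theorem 2.1 to a smooth projective model of $W$. Shrink the resulting open set to an open set $O$ of $W$ which misses the other components of the fibre product. The image of $O$ contains a dense open subset of $\mathcal Y$. So it meets some $Z\times\{P\}\subset\mathcal Y$ with $Z$ bad.

Hence there are a component $Z'$ of the preimage of $Z$ and a point $b'\in B'$ over $P$ such that $Z'\times\{b'\}$ meets $O$. This variety lies in $W$, and Theorem 2.1 says that it is of general type. That contradicts the badness of $Z$. ∎

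## 6. Entire curves and integral points

*Proof of Theorem 1.2.* Take the set $\Sigma$ of Theorem 5.3. Part (a) follows from that theorem, and its optimality from Proposition 4.1.

(b) Let $Y$ be the Zariski closure of the curve in its stratum. It is good, so it is not a curve. Since $\mathbb C$ is simply connected, the entire curve lifts to a component of the preimage of $Y$, in which it is Zariski dense. It then lifts to a smooth projective model of this component. The model is of general type, and its dimension is not two by Theorem 2.3.

(c) Enlarge $S$ so that the ring of $S$-integers is principal and the given points have $S$-integral coordinates $x$ for which all $P_j(x)$ are $S$-units. The group of $S$-units is finitely generated. So adjoining all their roots of order $d_1(d+1)$ gives a finite extension of $K$, over which all the points lift to $\tilde{\mathcal U}_\emptyset$.

Suppose that there are infinitely many points. Then they are Zariski dense in some irreducible subvariety $Y$ of positive dimension, which is good. If $Y$ is a curve, this contradicts Siegel's theorem. Otherwise the lifts are dense in a component of the preimage of $Y$, which contradicts Theorem 2.2. ∎

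**Corollary 6.1.** *Suppose that no projective manifold of general type of dimension between $3$ and $n$ contains a Zariski dense entire curve. Then Conjecture 1.1 holds in $\mathbb P^n$ for all tuples of degrees, with exceptional set $\Sigma$.*

*Proof.* By (b), no stratum of a tuple $P\notin\Sigma$ contains a nonconstant entire curve. Green's theorem [Gr] then gives completeness and hyperbolic embedding. ∎

## 7. Families of polynomial curves

Fix $c$ as in Theorem 1.3 and put $\kappa=d-2n-c$. Fix also $C_0\ge1$ and $\varepsilon>0$. Let $t$ and $\Lambda$ be positive integers, and put $L=d\Lambda^4$.

**Definition 7.1.** A *$(t,\Lambda)$-pair* consists of $P\in V$ and a polynomial map $F:\mathbb C\to\mathbb C^{n+1}$ of degree at most $\Lambda^4$ such that:

1. $\|P\|\le C_0$ and $1\le\|F(0)\|\le C_0$, while $\|F(0)\wedge F'(0)\|$ and all $|P_j(F(0))|$ are at least $1/C_0$.
2. On the unit circle, $\log\|F\|$ and all $\log|P_j(F)|$ are at most $\Lambda^3$ in absolute value.
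3. $\kappa M_L(F)-\sum_jM_L(P_j(F))\ge\varepsilon t$.

The components of $F$ may have common zeros.

**Proposition 7.2.** *For each positive integer $\ell$ there are $\eta_0,C_1>0$ with the following property. Let $0<\eta<\eta_0$ and $\Lambda_t=\lceil e^{\eta t}\rceil$. For each large $t$, let $F_{t,u}$, $u\in\mathbb R^\ell$, be a family of polynomial maps of degree at most $\Lambda_t^4$. Assume that their coefficients are rational functions of $u$ of degree at most $\Lambda_t^\ell$, with a common denominator without real zeros.*

*Let $E$ be the set of $P$ such that, for infinitely many $t$, some $(F_{t,u},P)$ is a $(t,\Lambda_t)$-pair. Then*
$$\dim_HE\le2(N-c-1)+C_1\eta.$$
*The real tuples in $E$ form a set of dimension at most $N-c-1+C_1\eta$.*

*Proof.* Put $s=2(N-c-1)$. For the second claim, put $s=N-c-1$ and restrict to real $P$ throughout. We write $\Lambda=\Lambda_t$.

The set $A_t$ of those $(u,P)$ which give a $(t,\Lambda)$-pair is semialgebraic of complexity $\Lambda^{O(1)}$. Indeed, on the unit circle $\|F\|^2$ and $|P_j(F)|^2$ are Laurent polynomials in $\zeta$. Their products over $\zeta^L=\omega$ are Laurent polynomials in $\omega$. After exponentiation, conditions 2 and 3 thus involve boundedly many quantified variables and degrees $\Lambda^{O(1)}$. All exponents $O(1)$ in this proof are independent of $\eta$ and $t$.

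Let $E_t$ be the projection of $A_t$ to $V$. Then $E=\limsup E_t$ is a Borel set. Put
$$\beta=\frac{\varepsilon}{2N},\qquad\delta=\delta_t=e^{-\beta t},\qquad\gamma=\frac{2C_2\eta}{\beta},$$
where $C_2$ is the exponent which appears in step b). We take $\eta$ so small that $2\gamma<1$. We assume $\dim_HE>s+2\gamma$ and derive a contradiction in four steps.

**a) A projection with a large neighbourhood.** By the projection theorem of Marstrand and Mattila [Ma], there is an orthogonal projection $\pi$ onto a real subspace $\mathbb R^{s+1}$ with $\dim_H\pi(E)>s+2\gamma$. Let $B_t$ be the open $\delta$-neighbourhood of $\pi(E_t)$ in $\mathbb R^{s+1}$.

For infinitely many $t$, the volume of $B_t$ is at least $\delta^{1-\gamma}$. Otherwise $\pi(E_t)$ could be covered by $O(\delta^{-s-\gamma})$ balls of radius $2\delta$ for all large $t$. Since $\sum_t\delta_t^\gamma<\infty$, the set $\pi(E)$ would then have zero Hausdorff measure in dimension $s+2\gamma$. We fix a large $t$ with this volume bound.

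**b) A point with small derivatives.** Choose a map $z\mapsto(u(z),P(z))$ from $B_t$ to $A_t$, of complexity $\Lambda^{O(1)}$, with $\|\pi P(z)-z\|<\delta$. Write $F=F_{t,u(z)}$. For $|\zeta|=1$ consider the following functions of $z$:
$$P,\quad\frac{\pi P-z}{\delta},\quad\frac{F(\zeta)}{\|F(\zeta)\|},\quad\frac{P_j(F(\zeta))}{|P_j(F(\zeta))|},\quad\log\|F(\zeta)\|,\quad\log|P_j(F(\zeta))|.$$
They are all $O(\Lambda^3)$. The first four have complexity $\Lambda^{O(1)}$, uniformly in $\zeta$. The last two are logarithms of such functions, so they too have $\Lambda^{O(1)}$ intervals of monotonicity on each line. Hence (2) applies to the real components of all of them.

Integrate (2) over $\zeta$ and divide by the volume of $B_t$. We find a point $z$ near which the section is $C^1$, and at which the gradients of all these functions have mean over $\zeta$ at most $\Lambda^{C_2}\delta^{\gamma-1}$. By the choice of $\gamma$, the quantity $\Lambda^{C_2}\delta^\gamma$ tends to zero as $t\to\infty$.

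For large $t$ this has two consequences. First,
$$\|\pi\circ dP-\mathrm{id}\|\le\tfrac12.\tag{6}$$
Second, consider the fields $(\partial F/\partial z_i,\,\partial P/\partial z_i)$ along $\zeta\mapsto(F(\zeta),P)$. They are polynomial in $\zeta$, and their norms $|\cdot|$ have mean $O(1/\delta)$ on the unit circle. Here we use that $\lambda_j$ of the $i$-th field equals $\partial\big(P_j(F)\big)/\partial z_i$.

**c) Independent variations.** By (6), $\|dP(w)\|\ge\frac12\|w\|$ for all real $w$. We claim that the complexification $\mathbb C^{s+1}\to V$ of $dP$ has at least $N-c$ singular values $\ge\frac12$. In the real case this is immediate.

In the complex case, suppose that the claim fails. Then there is a complex subspace $W$ of dimension $N-c-1$ such that the projection of $dP$ to $W^\perp$ has norm less than $\frac12$. As $W$ has real dimension $s$, some real unit vector $w$ has $dP(w)\in W^\perp$. Then $\|dP(w)\|<\frac12$, which is impossible.

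Taking complex combinations with bounded coefficients, we obtain polynomial fields
$$v_i=(A_i(\zeta),Q_i),\qquad1\le i\le N-c.$$
The $Q_i$ are constant and orthonormal. By concavity of the logarithm, $M(|v_i|)\le\beta t+O(1)$.

**d) The Jacobian.** Add the two fields $(F,0)$ and $(F',0)$. The first has bounded norm. The mean of the logarithm of the norm of the second is $O(\log\Lambda)$, by Lemma 2.4.

At $\zeta=0$, the exterior product of these $N-c+2$ fields has Euclidean norm at least $\|F(0)\wedge F'(0)\|\ge1/C_0$. Moreover $(F(0),P)$ lies in a fixed compact set on which the fields (4) span the tangent space. So we can add $n+c-1$ of the fields (4) in such a way that the determinant $J(\zeta)$ of all $N+n+1$ fields satisfies $\log|J(0)|\ge-O(1)$.

Each added field has norm $O(1)$ or $O(\|F\|)$, and $M(F)\ge\log\|F(0)\|\ge0$. Since $J$ is a polynomial, Jensen's inequality and Lemma 3.2 give
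$$-O(1)\le M(J)\le(n+1-d)M(F)+\sum_jM(P_j(F))+(n+c-1)M(F)+N\beta t+O(\log\Lambda).$$
That is,
$$\kappa M(F)-\sum_jM(P_j(F))\le\tfrac12\varepsilon t+O(\eta t)+O(1).$$
For small $\eta$ and large $t$, this contradicts condition 3 and Lemma 2.4. The proposition follows with $C_1=4C_2/\beta$. ∎

## 8. A second main theorem

We first place all differentially algebraic curves in countably many families.

**Lemma 8.1.** *Let $x_1,\dots,x_n$ be differentially algebraic meromorphic functions on $\mathbb C$. Outside a discrete set, they are the first $n$ coordinates of a trajectory of a polynomial vector field $\xi$ with rational coefficients on some $\mathbb C^p$.*

*Proof.* Differentiate an equation for $x_i$ of minimal order, and of minimal degree for that order. This expresses the next derivative of $x_i$ rationally in the preceding ones. So the differential field generated by the $x_i$ is finitely generated over $\mathbb C$ as a field.

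Choose generators $y_i$ starting with $x_1,\dots,x_n$, and write $y_i'=A_i(y)/B(y)$. Adjoining $1/B(y)$ as a coordinate makes the system polynomial. Adjoining its coefficients as coordinates with derivative zero makes the coefficients rational. ∎

Fix such a field $\xi$. For $y\in\mathbb C^p$, let $x_y$ denote the first $n$ coordinates of the formal trajectory starting at $y$. For real $b,b'$ put
$$X(\zeta)=\Big(1,\;x_y\Big(\frac{b\zeta}{1+b'\zeta}\Big)\Big).$$
The coefficient of $\zeta^l$ in $X$ is a polynomial of degree $O(l+1)$ in $(y,b,b')$.

Put $\sigma_0=1+2/\Lambda$. Consider the polynomials $q$ of degree less than $\Lambda^4$ with $q(0)=1$, and truncate $qX$ modulo $\zeta^{\Lambda^4}$. Among these truncations, let $\Phi$ be the one of least $L^2$ norm on the circle $|\zeta|=\sigma_0$.

The first component of a truncation is $q$ itself. So this least squares problem has a positive definite Gram matrix. By Cramer's rule, the maps
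$$F_{t,u}(\zeta)=\Phi(\sigma\zeta),\qquad u=(y,b,b',\sigma),\quad\Lambda=\Lambda_t,\tag{7}$$
have coefficients which are rational functions of the real coordinates of $u$, of degree $O(\Lambda^8)$, with a common positive denominator. After adding dummy parameters, Proposition 7.2 applies to them with an $\ell$ depending only on $\xi$.

**Proposition 8.2.** *Let $f=[1:x_1:\dots:x_n]$ be transcendental, not contained in $D_P$, and given by a trajectory of $\xi$. Suppose that*
$$m(f,r)\ge(2n+c+3\varepsilon)\,T(f,r)\tag{8}$$
*for an unbounded set of regular radii. Then there is $C_0$ such that, for every $0<\eta<1$ and infinitely many $t$, some $(F_{t,u},P)$ is a $(t,\Lambda_t)$-pair.*

*Proof.* Choose $a\in(0,1)$ at which the trajectory is holomorphic, with $x'(a)\ne0$ and $f(a)\notin D_P$. Let $y$ be its value at $a$. Let $r$ be a large radius as in (8), and put $T=T(f,r)$ and $t=\lfloor T\rfloor$. Note that $rT=e^{o(t)}$.

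**a) Change of centre.** Take $b=r-a^2/r$ and $b'=a/r$. Then $\varphi(\zeta)=a+b\zeta/(1+b'\zeta)$ maps the unit disc onto $\{|z|<r\}$, and $g=f\circ\varphi$ is represented by $X$ near $0$.

The harmonic measures of $\{|z|<r\}$ at $a$ and at $0$ have ratio $1+o(1)$. By the maximum principle, the same holds on $2\le|z|<r$ for the Green functions with poles at $a$ and at $0$. On $|z|\le2$, their difference has bounded integral against the area form of $f$. Hence
$$T(g,1)=(1+o(1))T,\qquad m(g,1)=(1+o(1))\,m(f,r).$$

Put $\tau=1/(2rT)$. Then $\varphi$ maps $\{|\zeta|\le1+\tau\}$ into $\{|z|\le r+1/T\}$. As $r$ is regular, the characteristic and counting functions of $g$ are $O(t)$ at radius $1+\tau$. They are nonnegative, increasing, and convex in the logarithm of the radius. So on $[1,\sigma_0]$ they vary by $O(t/(\tau\Lambda))=o(1)$. By Jensen's formula, so does $m(g,\cdot)$.

**b) Size of $\Phi$.** Let $G$ be a reduced representation of $g$ on $|\zeta|\le\sigma_0$. After multiplying by a function without zeros, we may assume that $G(0)=X(0)$ and that $\|G\|$ is constant on the boundary circle. The constant is then $\|X(0)\|e^{T(g,\sigma_0)}$.

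Since $G=G_0X$ and $G_0(0)=1$, the truncation of $G$ competes in the definition of $\Phi$. So the $L^2$ norm of $\Phi$, for the normalized measure on that circle, is at most this constant. For $\sigma\le\sigma_0$, the map $F(\zeta)=\Phi(\sigma\zeta)$ therefore satisfies
$$M(F)\le(1+o(1))T.\tag{9}$$
Also, $\|\Phi\|$ and $\|G\|$ are at most $e^{O(t)}$ on $|\zeta|\le1+7/(4\Lambda)$.

**c) Choice of $\sigma$.** Consider $w=\Phi_0G_0\prod_jP_j(G)$. Its value at $0$ is a fixed nonzero number. By Jensen's formula it has $O(t\Lambda)$ zeros in $|\zeta|\le1+3/(2\Lambda)$.

Choose $\sigma\in[1,1+1/\Lambda]$ at distance at least $\Lambda^{-3}$ from the moduli of these zeros. The Poisson–Jensen formula on the disc of radius $1+3/(2\Lambda)$ gives $\log|w|\ge-O(t^2\Lambda)$ on $|\zeta|=\sigma$. So for large $t$, each factor of $w$ has modulus at least $e^{-\Lambda^2}$ on this circle.

**d) Comparison of $\Phi$ and $G$.** The functions $\Phi_iG_0-\Phi_0G_i$ vanish to order at least $\Lambda^4$ at $0$. By the Schwarz lemma, they are at most $e^{-\Lambda^3/4}$ in modulus on $|\zeta|=\sigma$. On this circle we thus have
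$$\Big\|\frac{\Phi}{\Phi_0}-\frac G{G_0}\Big\|\le e^{-\Lambda^3/5},\qquad1\le\Big\|\frac G{G_0}\Big\|\le e^{2\Lambda^2},\qquad\Big|P_j\Big(\frac G{G_0}\Big)\Big|\ge e^{-2\Lambda^2}.$$
Replacing $G/G_0$ by $\Phi/\Phi_0$ therefore changes the norm and the values of the $P_j$ by factors $1+o(1)$. This gives condition 2 of Definition 7.1. Together with a) and (8), it also gives
$$d\,M(F)-\sum_jM(P_j(F))=m(g,\sigma)+o(1)\ge(2n+c+3\varepsilon-o(1))T.$$
Subtracting $(2n+c)M(F)$ and using (9) and Lemma 2.4, we obtain condition 3.

Finally $F(0)=(1,x(a))$, and
$$\|F(0)\wedge F'(0)\|\ge\sigma b\,\|x'(a)\|\ge\|x'(a)\|.$$
So condition 1 holds with a $C_0$ depending only on $f$, $a$ and $P$. ∎

*Proof of Theorem 1.3.* Let $E_c$ be the set of $P$ for which the conclusion fails for some $f$. By the First Main Theorem and Borel's lemma, such an $f$ satisfies (8), for some rational $\varepsilon>0$, on an unbounded set of regular radii. After permuting the coordinates we may assume $f_0\not\equiv0$.

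By Lemma 8.1 and Proposition 8.2, $E_c$ is a countable union of subsets, indexed by the permutation, the field $\xi$, the number $\varepsilon$ and an integer $C_0$. For every small $\eta$, each of these subsets lies in the set $E$ which Proposition 7.2 attaches to the family (7). Letting $\eta\to0$ gives both upper bounds on the dimension.

For the lower bound, apply Proposition 4.1 with $e=2n+c+1$. If $p,q$ are the two points of contact, the curve $f(z)=[p+e^zq]$ satisfies
$$T(f,r)=\frac r\pi+O(1),\qquad N_f(D_P,r)\le(d-2n-c-1)\frac r\pi+O(\log r).$$
It violates (1). So $E_c$ contains a constructible set of complex dimension $N-c-1$. ∎

**Corollary 8.3.** *The tuples $P$ for which $\mathbb P^n\setminus D_P$ contains a nonconstant differentially algebraic entire curve form a set of Hausdorff codimension exactly $2(d-2n)$ in $V$. Among real tuples, they have codimension at least $d-2n$.*

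*Proof.* If the curve is rational, compose it with the exponential function. Then apply Theorem 1.3 with $c=d-2n-1$. The lines of Proposition 4.1 with $e=d$ show that the first bound is attained. ∎
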